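\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\dn}{{\downarrow}}
\newcommand{\Num}{\mathsf{Num}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\ATR}{\mathrm{ATR}_0}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\Pow}{\mathrm{Pow}}

\begin{document}

\title[Ordinal Notations from Copying]{Ordinal Notations from Copying:\\ Second Order Arithmetic to ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give explicit primitive recursive notation systems for the proof-theoretic ordinals of second order arithmetic, of the set theories corresponding to higher order arithmetic, and of ZFC. Each system is generated from a finite diagram by two rules which copy finite configurations of points. For second order arithmetic, two points and one rule suffice. Over $\ATR$, the well-foundedness of each system is equivalent to the $\Pi^1_1$-soundness of the corresponding theory. The proof uses a forcing relation in which a condition is strengthened by moving finitely many ordinals downward.
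\end{abstract}

\maketitle

\section{Introduction}

This paper determines the proof-theoretic ordinals of second order arithmetic $Z_2$, of set theory with any finite number of power sets, and of $\ZFC$, in terms of explicit notation systems.\footnote{The proof-theoretic ordinal $|T|$ is the supremum of the order types of the primitive recursive well-orders which $T$ proves to be well-founded. Statements about $|\ZFC|$ presuppose that $\ZFC$ is $\Pi^1_1$-sound.} For each of these theories $T$ we define a primitive recursive linear order $O_T$ by a procedure which repeatedly copies parts of a finite diagram. The definition mentions no formulas or proofs. We show that $T$ proves every proper initial segment of $O_T$ to be well-founded, that $O_T$ has order type $|T|$, and that $\ATR$ together with the well-foundedness of $O_T$ proves the consistency of $T$. The full statement is Theorem~\ref{thm:main}.

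Our starting point is Towsner's qualitative analysis of $Z_2$ \cite{T1}. It concludes that $\Sigma_1$ theorems have cut-free proofs, using ordinal bounds which are not calculated. Its sequels \cite{T2,T3} treat fragments of $Z_2$. Arai \cite{A2} gives an ordinal analysis of $\Pi_N$-collection, which reaches $Z_2$, and this is the strongest analysis by recursive notations that we know of. Arai's earlier work on $\ZF$ \cite{A1} bounds definable countable ordinals, not recursive ones. Taranovsky \cite{Ta} has proposed systems whose strength beyond $Z_2$ is conjectural.

The notations come from Carlson's patterns of resemblance \cite{C1,C2}, in which a relation $a<_k b$ between ordinals expresses a degree of elementarity. Pure patterns of order two characterize the ordinal of $\Pi^1_1\text{-}\mathrm{CA}_0$ (see \cite{W}), and it has been conjectured that patterns also characterize the ordinal of $Z_2$ (see the introduction of \cite{Fre}). Our first copying rule is a reflection property of this kind, in essentially the form Hunter \cite{H} uses to prove that the Bashicu matrix system is well-ordered. Our second rule is a finite form of G\"odel's condensation lemma, in the spirit of Carlson's proposed patterns of embeddings, which are described in \cite{W}. Proving such rules well-founded by means of elementary substructures is a familiar idea. Our main contribution is the converse: the rules already have the full strength of the theory.

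The difficulty is that $a<_k b$ only lets us copy a finite configuration of points from below $b$ to below $a$. If we build the constructible hierarchy along such an order, the copy need not satisfy the same formulas as the original. Indeed, our ordinals are recursive, so these levels of the hierarchy satisfy very little set theory.

We therefore replace truth with a notion which copying does preserve. A negation $\neg\phi$ will be \emph{forced} at $b$ when there is a finite configuration below $b$ such that $\phi$ is not forced in any copy of that configuration. Copies may only move points downward, so this is a legitimate definition by transfinite recursion. Every forced statement then has a finite certificate, and reflecting the certificate reflects the statement.

The copies used for $\neg\phi$ must preserve the relations $x<_i b$ only up to a degree determined by $\phi$. This is what makes reflection work, but it also means that different negations are interpreted by different classes of copies. The key step, Lemma~\ref{lem:neg}, shows that negation introduction is nevertheless sound, at the cost of one degree of reflection each time it is used. A finite proof incurs only a finite cost.\footnote{The forced sentences are not claimed to be closed under the $\omega$ rule, and we do not obtain an $\omega$-model.}

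We obtain bounds on the heights of cut-free deductions (Corollary~\ref{cor:cutfree}), but we do not give a cut-reduction procedure or normal forms in terms of collapsing functions. For $Z_2$ the copying procedure produces a linear order directly. For the stronger theories it produces a well-founded relation, from which we pass to a Kleene--Brouwer order. We do not identify our order for $Z_2$ with the core of any of Carlson's structures or with the Bashicu matrix system.

\section{Set Theory}

\subsection{Theories}

$\ZF^-$ is $\ZF$ without power set, formulated with the schemes of separation, collection, and foundation. $\ZFC^-$ adds that every set can be well-ordered. We set
\[T_n=\ZFC^-+\text{``}\mathcal P^n(\omega)\text{ exists''}.\]
Throughout, $T$ is either some $T_n$ or $\ZFC$. The theory $T_n$ is the usual set-theoretic counterpart of arithmetic of order $n+2$; see \cite{Mc}. In particular $T_0=\ZFC^-$ has the same $\Pi^1_1$ (indeed $\Pi^1_4$) theorems as $Z_2$ \cite[Proposition 1.4]{MS}, so $|T_0|=|Z_2|$.

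We use the following standard facts about $L$, all provable in $\ZF^-$. The class $L$ satisfies $\ZFC^-+V=L$ and the condensation lemma. For each fixed $m$ there are unboundedly many $\gamma$ with $L_\gamma\prec_{\Sigma_m}L$. A $\Pi^1_1$ sentence which holds in $L$ is true, since the associated tree has a rank function.

\subsection{Language and Inference Rules}

We will pass through an intermediate theory without extensionality or foundation.

\begin{definition}
The language $\mathcal L$ has one sort and no function symbols. Its relation symbols are $=$, $\in$, unary symbols $\Num$ and $U$, and a symbol $\dot R$ for each primitive recursive relation $R$. Formulas are built from atomic formulas, among which we count $\bot$, using $\wedge$, $\neg$, and $\exists$.

The \emph{degree} of a formula is its depth of nested negations:
\begin{itemize}
\item atomic formulas have degree $0$,
\item $\deg(\phi\wedge\psi)=\max\{\deg\phi,\deg\psi\}$ and $\deg\exists x\,\phi=\deg\phi$,
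\item $\deg\neg\phi=\deg\phi+1$.
\end{itemize}
\end{definition}

Other connectives are classical abbreviations. In particular $\forall\vec x\,(\alpha\to\beta)$ means $\neg\exists\vec x\,(\alpha\wedge\neg\beta)$, with any bounds on $\vec x$ included in $\alpha$. A universally quantified biconditional is the conjunction of two such formulas. Arithmetic formulas, possibly containing $U$, are written in $\mathcal L$ by using graphs of functions and restricting quantifiers to $\Num$.

The \emph{intuitionistic rules} are the natural deduction rules for $\wedge,\neg,\exists,\bot$, and $=$. We write $\Gamma\vdash\phi$ for classical derivability, which adds double negation elimination. Since $\forall$ is not primitive, Glivenko's theorem applies.

\begin{lemma}\label{lem:glivenko}
If $\Gamma\vdash\phi$ then $\neg\neg\phi$ is derivable from $\Gamma$ by the intuitionistic rules.
\end{lemma}
\begin{proof}
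By induction on the derivation. Each rule, including double negation elimination, becomes intuitionistically derivable when its conclusion and the conclusions of its premises are doubly negated.
\end{proof}

\subsection{An Intensional Theory}

\begin{definition}
The theory $W$ consists of the universal closures of:
\begin{itemize}
\item (Numbers) the axioms of Peano arithmetic for $\Num$, including the definitions of the symbols $\dot R$, and the statement that the elements of a number are exactly the smaller numbers,
\item (Induction) induction on $\Num$ for all formulas of $\mathcal L$,
\item (Separation) $\exists t\,\forall x\,(x\in t\leftrightarrow x\in u\wedge\phi)$, where $t$ is not free in $\phi$,
\item (Reflection) for each $\phi(\vec x,y)$ and tuple $\vec p$, there is a transitive $v$, containing $\vec p$ and all numbers, such that $\forall\vec x\in v\,(\exists y\,\phi\to\exists y\in v\,\phi)$.
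\end{itemize}
The scheme $\Pow(u,w)$ consists of the formulas
\[\forall\vec p\in u\ \exists t\in w\ \forall x\in u\,(x\in t\leftrightarrow\phi(x,\vec p,w)).\]
Here and in Reflection, all free variables of $\phi$ are displayed.

The theory $W_{T_n}$ has distinguished free variables $u_1,w_1,\ldots,u_n,w_n$. It consists of $W$ together with, for $1\le i\le n$:
\begin{itemize}
\item $u_i$ is transitive, contains all numbers, and contains $w_j$ for each $j<i$,
\item $\Pow(u_i,w_i)$.
\end{itemize}
$W_{\ZFC}$ is $W_{T_1}$ together with $\exists y\,\phi\to\exists y\in u_1\,\phi$ for each $\phi$ with only $y$ free.
\end{definition}

The strength of $\Pow(u,w)$ comes from allowing $w$ itself to occur in $\phi$.

\begin{lemma}\label{lem:zfminus}
$W$ interprets $\ZF^-$, in such a way that $\Num$, with its arithmetic, is provably isomorphic to the $\omega$ of the interpretation.
\end{lemma}
\begin{proof}
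We use the usual bisimulation quotient, as in \cite{Fri}. Reflection and Separation give pairs, unions, collection, and a set of all numbers, although these sets need not be unique. A Kuratowski pair still determines its coordinates, so every definable relation on a set is coded by a set of pairs.

Call $z$ \emph{bad} if each $y\in z$ has an element in $z$, and call $x$ \emph{well-founded} if it belongs to no bad set. Then $x$ is well-founded if and only if all its elements are. Induction along $\in$ holds on the well-founded sets for every formula, since otherwise the well-founded counterexamples in a suitable transitive set would form a nonempty bad set.

For well-founded $x,y$, write $x\sim y$ if some bisimulation coded by a set relates them. The restriction of $\sim$ to a transitive set is itself a coded bisimulation. It follows that $\sim$ is an equivalence relation, and that $x\sim y$ holds exactly when each element of either set is equivalent to an element of the other. Interpret equality by $\sim$ and membership by $\exists y'\in y\,(x\sim y')$. Extensionality and foundation follow from what we have just shown. Interpreted formulas respect $\sim$, so pairing, union, separation, and collection are inherited from $W$.

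By Induction, the numbers are well-founded, are pairwise inequivalent, and represent exactly the finite ordinals, with the same arithmetic. The set of all numbers gives the axiom of infinity.
\end{proof}

In the rest of this section, $L$ is the constructible universe of this interpretation. A function with values in the interpretation means a relation which is functional up to $\sim$. Its arguments need not be well-founded.

\begin{lemma}\label{lem:power}
The following is provable in $W+\Pow(u,w)$, as a scheme. Suppose $A\in L$ is the range of a function $f$ which is definable from $\vec p\in u$ and has $\dom f\subseteq u$. Then $\mathcal P(A)\cap L$ belongs to $L$. Moreover, it is the range of a function which is definable from $\vec p,w$ and whose domain is contained in $w$.
\end{lemma}
\begin{proof}
For $t\in w$ let $f[t]=\{f(x)\mid x\in t\cap\dom f\}$. This is a set of the interpretation, by collection and Separation. Suppose some constructible subset of $A$ is not of this form, and let $B$ be the $<_L$-least one. Then $B$ is definable from $\vec p,w$. Applying $\Pow(u,w)$ to the formula ``$x\in\dom f$ and $f(x)\in B$'' gives $t\in w$ with $f[t]=B$, a contradiction.

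So $t\mapsto f[t]$, restricted to those $t\in w$ with $f[t]\in L$, has range $\mathcal P(A)\cap L$. By collection in $W$ this range is contained in some $L_\gamma$ with $A\in L_\gamma$, and therefore belongs to $L_{\gamma+1}$.
\end{proof}

\begin{theorem}\label{thm:interp}
If $\theta$ is arithmetic and $T$ proves the sentence $\forall X\subseteq\omega\ \theta(X)$, then $W_T\vdash\theta(U)$.
\end{theorem}
\begin{proof}
We first check that $W_T$ proves each axiom of $T$ relativized to $L$. For $T_n$, begin with the isomorphism from $\Num$ onto $\omega$ and apply Lemma~\ref{lem:power} $n$ times. After step $i<n$ the parameters $w_1,\ldots,w_i$ belong to $u_{i+1}$, and $w_i\subseteq u_{i+1}$ by transitivity, so the lemma applies again.

For $\ZFC$, suppose some set in $L$ has no power set in $L$. By the additional scheme, some such set $A$ has a representative $A_0\in u_1$. Since $u_1$ is transitive, Lemma~\ref{lem:power} applies to the function taking each element of $A_0$ to the set it represents. So $A$ does have a power set in $L$, a contradiction.

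Therefore $\forall X\,\theta(X)$ holds in $L$, and hence in the whole interpretation. Apply it to the set of numbers satisfying $U$, which exists by Separation.
\end{proof}

\section{Maps on Diagrams}

\subsection{Frames}

\begin{definition}
A \emph{diagram} is a set of \emph{points} together with:
\begin{itemize}
\item binary relations ${<_0}\supseteq{<_1}\supseteq{<_2}\supseteq\cdots$, where $<_0$, also written $<$, is a strict partial order,
\item a four-place relation $(\bar d,\bar c)\lhd(d,c)$ which implies $\bar d<\bar c<d<c$.
\end{itemize}
We write $\dn b$ for $\{x\mid x<b\}$. A \emph{ranked diagram} also has a function $\rho$ from points to a well-order such that $x<y$ implies $\rho(x)<\rho(y)$.
\end{definition}

One may think of $a<_k b$ as saying that $L_a$ is elementary in $L_b$ to degree $k$, and of $(\bar d,\bar c)\lhd(d,c)$ as saying that $L_{\bar c}$ embeds in $L_c$ with critical point $\bar d$ sent to $d$. We do not require $<_k$ to be transitive when $k>0$.

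\begin{definition}
In a ranked diagram, let $F\subseteq\dn b$ be finite and let $k\le\omega$. A \emph{$k$-map} $h:(F,b)\to b'$ is a function $h:F\to\dn b'$ such that:
\begin{itemize}
\item whenever $\lhd$ or any $<_i$ holds of points of $F$, it holds of their images,
\item if $x\in F$, $i\le k$, and $x<_i b$, then $h(x)<_i b'$,
\item $\rho(b')\le\rho(b)$, and $\rho(h(x))\le\rho(x)$ for all $x\in F$.
\end{itemize}
\end{definition}

Maps need not be injective or preserve the failure of a relation. Identity functions are $k$-maps, $k$-maps are closed under restriction and composition, and a $k$-map is a $j$-map for $j\le k$. We will often use the following observation.
\begin{equation}\label{eq:inner}
\parbox{0.85\textwidth}{If $h:(F,b)\to b'$ is a $0$-map, $a\in F$, and $G\subseteq F\cap\dn a$, then $h$ restricts to an $\omega$-map $(G,a)\to h(a)$.}
\end{equation}

\begin{definition}
A \emph{frame} is a ranked diagram satisfying two copying rules.
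\begin{itemize}
\item[(R)] If $a<_{k+1}b$ and $F\subseteq\dn b$ is finite, there is a $k$-map $(F,b)\to a$ which fixes each point of $F\cap\dn a$.
\item[(C)] If $(\bar d,\bar c)\lhd(d,c)$ and $F\subseteq\dn c$ is finite with $d\in F$, there is an $\omega$-map $(F,c)\to\bar c$ which fixes each point of $F\cap\dn\bar d$ and sends $d$ to $\bar d$.
\end{itemize}
A point $b$ is \emph{$M$-good} if $b<_M e$ for some $e$.
\end{definition}

\begin{lemma}\label{lem:good}
In a frame, suppose $b$ is $(M+1)$-good and $F\subseteq\dn b$ is finite. Then there are $c,e<b$ with $F\subseteq\dn c$, $c<_M b$, and $c<_M e$.
\end{lemma}
\begin{proof}
Let $b<_{M+1}b^+$. Apply (R) to $F\cup\{b\}\subseteq\dn b^+$, and let $c$ be the image of $b$. As $F$ is fixed, $F\subseteq\dn c$. As $b<_M b^+$, we have $c<_M b$. Now apply (R) to $\{c,b\}$, and let $e$ be the image of $b$. As $c$ is fixed, $c<_M e$.
\end{proof}

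\subsection{Seeds}

The theories differ only in the finite diagram we start from.

\begin{definition}
Let $N\ge1$. The \emph{seed} $S_{T,N}$ is the following linearly ordered diagram, with only the listed relations and those they imply.
\begin{itemize}
\item $S_{T_0,N}$ consists of two points $b_*<_N b_*^+$.
\item For $n\ge1$, $S_{T_n,N}$ consists of points
\[\bar d_1<\bar c_1<d_1<\cdots<\bar d_n<\bar c_n<d_n<c_*<_N b_*<_N b_*^+,\]
with $(\bar d_i,\bar c_i)\lhd(d_i,c_*)$ for each $i$.
\item $S_{\ZFC,N}$ is $S_{T_1,N}$ with a new least point $a_*$ satisfying $a_*<_N b_*$.
\end{itemize}
A frame \emph{contains} $S_{T,N}$ if it has points satisfying these relations.
\end{definition}

A frame containing $S_{T,N+1}$ also contains $S_{T,N}$, on the same points.

\section{Forcing}

Throughout this section we fix a frame.

\subsection{Names and the Forcing Relation}

\begin{definition}
\emph{Names} and their finite \emph{supports} are defined inductively. The support of a formula with names as parameters is the union of their supports.
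\begin{itemize}
\item Each natural number is a name with empty support.
\item If $\phi(x)$ is a formula with names as parameters, with at most $x$ free, and $\supp\phi\subseteq\dn a$, then $[a,\phi]$ is a name with support $\{a\}\cup\supp\phi$.
\end{itemize}
A \emph{$b$-name} or \emph{$b$-sentence} is one whose support is contained in $\dn b$. We write $v_a$ for $[a,x=x]$.
\end{definition}

A map $h:(F,b)\to b'$ acts on names and formulas supported in $F$ by replacing each point with its image. Since $h$ preserves $<$, it takes names to $b'$-names.

We will need two different readings of $U$, so we isolate what is required of them.

\begin{definition}
An \emph{interpretation of $U$} is a relation $b\Vdash U(n)$ between points and natural numbers such that:
\begin{itemize}
\item if $a<b$ and $a\Vdash U(n)$ then $b\Vdash U(n)$,
\item if $b\Vdash U(n)$, there is a finite $F\subseteq\dn b$ such that $b'\Vdash U(n)$ for every $0$-map $(F,b)\to b'$.
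\end{itemize}
\end{definition}

\begin{definition}
Given an interpretation of $U$, we define $b\Vdash\phi$ for $b$-sentences $\phi$.
\begin{itemize}
\item $\bot$ is never forced, and $U(s)$ is not forced unless $s$ is a number.
\item $b\Vdash s=t$ iff $s$ and $t$ are the same name.
\item $b\Vdash\Num(s)$ iff $s$ is a number.
\item $b\Vdash\dot R\vec s$ iff $\vec s$ are numbers satisfying $R$.
\item For a number $n$, $b\Vdash s\in n$ iff $s$ is a number less than $n$.
\item $b\Vdash s\in[a,\psi]$ iff $s$ is an $a$-name and $a\Vdash\psi(s)$.
\item $b\Vdash\psi\wedge\chi$ iff $b\Vdash\psi$ and $b\Vdash\chi$.
\item $b\Vdash\exists x\,\psi(x)$ iff $b\Vdash\psi(s)$ for some $b$-name $s$.
\item $b\Vdash\neg\psi$ iff there is a finite $F$ with $\supp\psi\subseteq F\subseteq\dn b$ such that $b'\nVdash h\psi$ for every $(\deg\neg\psi)$-map $h:(F,b)\to b'$. We call $F$ a \emph{witness}.
\end{itemize}
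\end{definition}

This is a recursion on $\rho(b)$, with a side recursion on the number of logical symbols in $\phi$, not counting those inside names. The clause for $[a,\psi]$ lowers the rank, and the clause for negation shortens the formula without raising the rank.

The identity map shows that no point forces both $\psi$ and $\neg\psi$. Also, if $t$ is an $a$-name and $b\Vdash s\in t$, then $s$ is an $a$-name, by the transitivity of $<$.

\subsection{Absoluteness}

\begin{lemma}\label{lem:cert}
If $b\Vdash\phi$ then there is a finite $F$ with $\supp\phi\subseteq F\subseteq\dn b$ such that $b'\Vdash h\phi$ for every $(\deg\phi)$-map $h:(F,b)\to b'$.
\end{lemma}
We call such an $F$ a \emph{certificate}. Any larger finite subset of $\dn b$ is also a certificate.
\begin{proof}
By induction along the definition of forcing. For $U(n)$ this is an assumption. For all other atomic sentences except $s\in[a,\psi]$, the support suffices.

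Suppose $b\Vdash s\in[a,\psi]$. Let $G\subseteq\dn a$ be a certificate for $a\Vdash\psi(s)$ which contains $\supp s$, and let $F=G\cup\{a\}$. If $h:(F,b)\to b'$ is a $0$-map, then $hs$ is an $h(a)$-name, and $h(a)\Vdash(h\psi)(hs)$ by \eqref{eq:inner}. So $b'\Vdash hs\in[h(a),h\psi]$.

For a conjunction, take the union of two certificates. For $\exists x\,\psi$, take a certificate containing $\supp s$ for some forced instance $\psi(s)$. For $\neg\psi$, take a witness $F$. Since maps compose, $h[F]$ is then a witness for $b'\Vdash\neg h\psi$.
\end{proof}

\begin{lemma}\label{lem:abs}
Suppose $a<_{k+1}b$ and $\phi$ is an $a$-sentence with $\deg\phi\le k$. Then $a\Vdash\phi$ if and only if $b\Vdash\phi$.
\end{lemma}
\begin{proof}
If $b\Vdash\phi$, apply (R) to a certificate. The resulting $k$-map fixes $\supp\phi$, so $a\Vdash\phi$. This proves the downward direction for all $a,b,k,\phi$.

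We prove the upward direction by induction on $\phi$. Atomic sentences and conjunctions are immediate. The existential case holds because every $a$-name is a $b$-name.

Suppose $a\Vdash\neg\psi$ with witness $G$, and let $j=\deg\neg\psi\le k$. We claim that $G\cup\{a\}$ is a witness at $b$. Let $h:(G\cup\{a\},b)\to b'$ be a $j$-map. Since $a<_j b$, we have $h(a)<_j b'$. The sentence $h\psi$ is an $h(a)$-sentence of degree $j-1$. So if $b'\Vdash h\psi$, the downward direction gives $h(a)\Vdash h\psi$. By \eqref{eq:inner}, this contradicts the choice of $G$.
\end{proof}

\subsection{Soundness}

\begin{definition}
Let $\Gamma\cup\{\phi\}$ be a finite set of formulas of $\mathcal L$. We write $\Gamma\vDash_M\phi$ if, for every $M$-good $b$ and every substitution of $b$-names for the free variables, $b$ forces $\phi$ whenever it forces every member of $\Gamma$.
\end{definition}

This relation is preserved when $M$ increases.

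\begin{lemma}\label{lem:neg}
Suppose $\Gamma,\phi\vDash_M\bot$, where $M$ exceeds the degree of every formula in $\Gamma\cup\{\phi\}$. Then $\Gamma\vDash_{M+1}\neg\phi$.
\end{lemma}
\begin{proof}
Let $b$ be $(M+1)$-good. Fix a substitution of $b$-names, which we suppress, and suppose $b$ forces $\Gamma$. By Lemma~\ref{lem:good}, choose $c,e<b$ so that $\Gamma$ and $\phi$ are supported below $c$, $c<_M b$, and $c<_M e$. By Lemma~\ref{lem:abs}, $c$ forces $\Gamma$. Let $G\subseteq\dn c$ contain $\supp\phi$ and a certificate at $c$ for each member of $\Gamma$.

We claim that $F=G\cup\{c,e\}$ is a witness for $b\Vdash\neg\phi$. Let $j=\deg\neg\phi\le M$, and let $h:(F,b)\to b'$ be a $j$-map. Then:
\begin{itemize}
\item $h(c)$ is $M$-good, since $h(c)<_M h(e)$,
\item $h(c)$ forces $h\Gamma$, by \eqref{eq:inner} and the choice of $G$,
\item $h(c)<_j b'$, since $c<_j b$.
\end{itemize}
The first two facts and the hypothesis give $h(c)\nVdash h\phi$. The third and Lemma~\ref{lem:abs} then give $b'\nVdash h\phi$.
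\end{proof}

\begin{theorem}\label{thm:sound}
If $\Gamma$ is finite and $\Gamma\vdash\phi$, then $\Gamma\vDash_M\neg\neg\phi$ for some $M$ depending only on the derivation.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:glivenko}, it suffices to show that an intuitionistic derivation of $\psi$ from $\Gamma$ yields $\Gamma\vDash_M\psi$ for some such $M$. We use induction on the derivation. Negation introduction is Lemma~\ref{lem:neg}. Negation elimination holds because no point forces both a sentence and its negation. At a fixed $b$, the clauses for $\wedge,\exists,\bot,=$ are the ordinary truth conditions over the nonempty domain of $b$-names. So the remaining rules are sound, using the largest $M$ needed for their premises.
\end{proof}

\subsection{Embedding}

We first record how universal statements come to be forced. Let $\forall\vec x\,(\alpha\to\beta)$ be a $b$-sentence of degree $j$. Suppose we have shown that $b$ never forces both $\alpha(\vec s)$ and $\neg\beta(\vec s)$, for instance by showing that it forces $\beta(\vec s)$ whenever it forces $\alpha(\vec s)$. Suppose also that the argument used only:
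\begin{itemize}
\item the syntactic form of the parameters,
\item instances of $<_i$ and $\lhd$ within a finite $F\subseteq\dn b$ containing their supports,
\item relations $x<_i b$ with $x\in F$ and $i\le j$.
\end{itemize}
Every $j$-map $(F,b)\to b'$ preserves these hypotheses, so the same argument applies at $b'$. Therefore $F$ is a witness for $b\Vdash\forall\vec x\,(\alpha\to\beta)$. We refer to this as \emph{uniformity}.

For example, $b\Vdash s\in v_a$ exactly when $s$ is an $a$-name. So by uniformity, every $b>a$ forces that $v_a$ is transitive and contains all numbers.

\begin{lemma}\label{lem:arith}
An arithmetic sentence with number parameters and without $U$ is forced at $b$ if and only if it is true. The same holds with $U$ if, for some set $X$, we interpret $b\Vdash U(n)$ as $n\in X$ and read $U$ as $X$.
\end{lemma}
\begin{proof}
By induction on the sentence, simultaneously for all $b$. In the negation case, use the fact that maps fix numbers.
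\end{proof}

\begin{lemma}\label{lem:W}
Each axiom of $W$, up to classical equivalence, is forced at all $M$-good points, for some $M$ depending only on the axiom.
\end{lemma}
\begin{proof}
If $\vDash_M\chi(\vec p)$ then $\exists\vec p\,\neg\chi\vDash_M\bot$. So by Lemma~\ref{lem:neg}, we may pass to universal closures after increasing $M$.

\emph{Numbers.} The arithmetic axioms follow from Lemma~\ref{lem:arith}. The description of the elements of a number follows by uniformity.

\emph{Induction.} Let $H$ be the conjunction of the base case and the inductive step for $\phi$. Classically, $\phi(x)$ follows from $H$ and the atomic formulas saying that $x$ is the number zero. Likewise $\phi(y)$ follows from $H$, $\neg\neg\phi(x)$, and the atomic formulas saying that $x,y$ are consecutive numbers. Take $M$ large enough for both derivations in Theorem~\ref{thm:sound}. If an $M$-good $b$ forces $H$, then ordinary induction on $n$ shows that $b\Vdash\neg\neg\phi(n)$ for every $n$. So
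\[\exists x\,(H\wedge\Num(x)\wedge\neg\phi(x))\vDash_M\bot,\]
and Lemma~\ref{lem:neg} gives the axiom.

\emph{Separation.} Let $\psi(x)$ be $x\in u\wedge\phi(x)$, with $b$-names as parameters, and let $k=\deg\psi$. If $b$ is $(k+2)$-good, Lemma~\ref{lem:good} gives $a<_{k+1}b$ with $\supp\psi\subseteq\dn a$. Let $t=[a,\psi]$. If $b$ forces either $s\in t$ or $\psi(s)$, then $s$ is an $a$-name. For such $s$, Lemma~\ref{lem:abs} gives
\[b\Vdash s\in t\iff a\Vdash\psi(s)\iff b\Vdash\psi(s).\]
Both $\forall x\,(x\in t\to\psi)$ and $\forall x\,(\psi\to x\in t)$ have degree at least $k+1$, so both are forced by uniformity.

\emph{Reflection.} Let $k=\deg\phi$. If $b$ is $(k+2)$-good, choose $a<_{k+1}b$ above the supports of $\vec p$, and take $v=v_a$. Suppose $\vec s$ are $a$-names and $b\Vdash\exists y\,\phi(\vec s,y)$. By Lemma~\ref{lem:abs}, $a\Vdash\phi(\vec s,t)$ for some $a$-name $t$. By the same lemma, $b\Vdash t\in v_a\wedge\phi(\vec s,t)$. The required universal statement has degree $k+2$, so uniformity applies. The other conditions on $v_a$ were noted above.
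\end{proof}

\begin{lemma}\label{lem:pow}
Suppose $(\bar d,\bar c)\lhd(d,c)$ and $c<_{k+2}b$. Then $b$ forces each instance of $\Pow(v_{\bar d},v_d)$ whose formula $\phi$ has degree $k$.
\end{lemma}
\begin{proof}
Let $\vec p$ be $\bar d$-names, and set $t=[\bar c,\phi(x,\vec p,v_{\bar d})]$. Since $\bar d<\bar c<d$, this is a $d$-name, so $b\Vdash t\in v_d$.

Let $s$ be a $\bar d$-name, and let $\chi$ be either $\phi$ or $\neg\phi$. Then
\[b\Vdash\chi(s,\vec p,v_d)\ \Longrightarrow\ c\Vdash\chi(s,\vec p,v_d)\ \Longrightarrow\ \bar c\Vdash\chi(s,\vec p,v_{\bar d}).\]
The first implication is Lemma~\ref{lem:abs}. For the second, apply (C) to a certificate containing $d$ and the supports of $s,\vec p$. The resulting map fixes $s$ and $\vec p$ and takes $v_d$ to $v_{\bar d}$.

Taking $\chi=\phi$, we see that $b\Vdash\phi(s,\vec p,v_d)$ implies $b\Vdash s\in t$. Of the relations between $c$ and $b$, this used only $c<_{k+1}b$. So by uniformity $b$ forces
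\[\forall x\,(x\in v_{\bar d}\wedge\phi(x,\vec p,v_d)\to x\in t),\]
which has degree at least $k+1$.

Taking $\chi=\neg\phi$, we see that $b\Vdash\neg\phi(s,\vec p,v_d)$ implies $\bar c\nVdash\phi(s,\vec p,v_{\bar d})$, and so $b\nVdash s\in t$. This used $c<_{k+2}b$. So by uniformity $b$ forces
\[\forall x\,(x\in v_{\bar d}\wedge x\in t\to\phi(x,\vec p,v_d)),\]
which has degree $k+2$.

We have found a suitable $t$ for every $\vec p$, using only the hypotheses of the lemma. The whole instance of $\Pow$ has degree at least $k+2$, so it too is forced by uniformity.
\end{proof}

From now on we take the axioms of $W$ in the forms verified in Lemma~\ref{lem:W}.

\begin{theorem}\label{thm:embed}
For each finite $\Gamma\subseteq W_T$ there is an $N$ with the following property. In every frame containing $S_{T,N}$, and for every interpretation of $U$, the point $b_*$ forces $\Gamma$ when $v_{\bar d_i}$ is substituted for $u_i$ and $v_{d_i}$ for $w_i$.
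\end{theorem}
\begin{proof}
The point $b_*$ is $N$-good, so for large $N$ Lemma~\ref{lem:W} covers the axioms of $W$ in $\Gamma$. Lemma~\ref{lem:pow} covers the instances of $\Pow$. We have seen that $v_{\bar d_i}$ is forced to be transitive and to contain all numbers. For $j<i$, $v_{d_j}$ is a $\bar d_i$-name, so $v_{d_j}\in v_{\bar d_i}$ is forced.

It remains to consider the additional scheme of $W_{\ZFC}$. Let $k=\deg\phi<N$. If $b_*\Vdash\exists y\,\phi$ then, as in the case of Reflection, $a_*<_{k+1}b_*$ gives an $a_*$-name $t$ with $b_*\Vdash\phi(t)$. Since $a_*<\bar d_1$, we have $b_*\Vdash t\in v_{\bar d_1}$. The axiom has degree $k+2$, so uniformity applies.
\end{proof}

\begin{cor}\label{cor:truth}
From a proof in $T$ of a $\Pi^1_1$ sentence we can compute an $N$ such that, if some frame contains $S_{T,N}$, then the sentence is true.
\end{cor}
\begin{proof}
Write the sentence as $\forall X\,\theta(X)$. Theorem~\ref{thm:interp} gives a finite $\Gamma\subseteq W_T$ with $\Gamma\vdash\theta(U)$. Take $N$ large enough for Theorems~\ref{thm:sound} and~\ref{thm:embed}. Given $X$, interpret $b\Vdash U(n)$ as $n\in X$. Then $b_*\Vdash\neg\neg\theta(U)$, so $\theta(X)$ is true by Lemma~\ref{lem:arith}.
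\end{proof}

\section{Ordinals, Quantitatively}

\subsection{Ordinal Bounds}

A second interpretation of $U$ gives a version of Gentzen's boundedness theorem. When $\sqsubset$ is a well-founded relation on $\mathbb N$, we write $|n|$ for the rank of $n$. We identify values of $\rho$ with ordinals.

\begin{theorem}\label{thm:bound}
Suppose $T$ proves that the primitive recursive relation $\sqsubset$ is well-founded. Then there is an $N$ such that, in every frame containing $S_{T,N}$, we have $|n|<\rho(b_*)$ for all $n$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:truth}, for large $N$ the existence of such a frame implies that $\sqsubset$ is well-founded. Let $b\Vdash U(n)$ mean that there are $c<b$ and a finite $G\subseteq\dn c$ such that
\[|n|\le\rho(c')\quad\text{for every $\omega$-map }(G,c)\to c'.\]
This is an interpretation of $U$. It clearly persists when $b$ increases. The set $G\cup\{c\}$ satisfies the second requirement, by \eqref{eq:inner} and composition of maps.

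The identity map shows that $b\Vdash U(n)$ implies $|n|<\rho(b)$. If $b\nVdash\neg U(n)$, then the empty set is not a witness, so some $b'$ with $\rho(b')\le\rho(b)$ forces $U(n)$. Therefore
\begin{equation}\label{eq:rank}
b\nVdash\neg U(n)\quad\Longrightarrow\quad|n|<\rho(b).
\end{equation}

Let $\psi(n)$ be $\forall m\,(m\sqsubset n\to U(m))$, which has degree $2$. Suppose $b$ is $4$-good and $b\Vdash\psi(n)$. By Lemma~\ref{lem:good}, choose $c<_3 b$. Then $c\Vdash\psi(n)$, with some certificate $G$. For any $\omega$-map $(G,c)\to c'$ we have $c'\Vdash\psi(n)$, and so $c'\nVdash\neg U(m)$ for each $m\sqsubset n$. By \eqref{eq:rank}, $|m|<\rho(c')$ for all these $m$, so $|n|\le\rho(c')$. Thus $b\Vdash U(n)$. By Lemma~\ref{lem:neg}, every $5$-good point forces the sentence
\[\mathrm{Prog}:\qquad\forall n\,(\Num(n)\wedge\psi(n)\to U(n)).\]

By Theorem~\ref{thm:interp}, there is a finite $\Gamma\subseteq W_T$ with $\Gamma,\mathrm{Prog},\Num(x)\vdash U(x)$. Take $N\ge5$ large enough for Theorems~\ref{thm:sound} and~\ref{thm:embed}. This choice does not depend on the frame. Then $b_*\Vdash\neg\neg U(n)$ for every $n$, and \eqref{eq:rank} gives $|n|<\rho(b_*)$.
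\end{proof}

\subsection{The Notation Systems}

We obtain notations by closing a seed freely under the two copying rules.

\begin{definition}
A \emph{request} in a finite diagram is an instance of $a<_{k+1}b$ or of $(\bar d,\bar c)\lhd(d,c)$. We \emph{serve} it as follows.
\begin{itemize}
\item For $a<_{k+1}b$, let $F=\dn b$. Let $h$ fix $\dn a$ pointwise and send the other points of $F$ to distinct new points. Add $h(x)<_i a$ whenever $x<_i b$ and $i\le k$.
\item For $(\bar d,\bar c)\lhd(d,c)$, let $F=\dn c$. Let $h$ fix $\dn\bar d$ pointwise, send $d$ to $\bar d$, and send the other points of $F$ to distinct new points. Add $h(x)<_i\bar c$ whenever $x<_i c$.
\end{itemize}
In both cases, also add the image under $h$ of every relation holding among points of $F$, and then close $<$ under transitivity. We call $a$, respectively $\bar c$, the \emph{target}. When $h(y)$ is new, we call it a \emph{copy} of $y$.
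\end{definition}

\begin{lemma}\label{lem:serve}
Serving a request produces a diagram and does not change $<$ on the old points. If $x$ is old, $h(y)$ is new, and $x<h(y)$, then $x<y$.
\end{lemma}
\begin{proof}
Call $y\in F$ \emph{settled} if $h(y)$ is old. By inspection, if $y$ is settled then already in the old diagram $h(y)\le y$ and $h(y)$ is below the target. Also, if $y<y'$ are both settled then already $h(y)<h(y')$.

Consider a chain of added inequalities which starts at an old point and whose intermediate points are new. It is the image of a chain in $F$ starting at a settled point, possibly followed by a step to the target. If it ends at an old point, its endpoints were therefore already ordered. If it ends at a new point $h(y)$, it starts at some $h(y_0)\le y_0<y$. This proves both claims about $<$.

It follows that there is no cycle through an old point. A cycle of new points would be the image of a cycle in $F$, so there are no cycles at all. The remaining conditions on a diagram are preserved under taking images.
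\end{proof}

\begin{definition}
Let stage $0$ be $S_{T,N}$. Obtain stage $s+1$ by serving, one after another, all the requests present at stage $s$. To be definite, number the points of the seed in increasing order, serve requests in lexicographic order, and give each batch of copies the next unused numbers in the order of the numbers of their originals. Let $P_{T,N}$ be the union of the stages.

Write $x\prec y$ if $x<z$ for some $z$ obtained from $y$ by taking copies zero or more times.
\end{definition}

The stages are primitive recursive in $s$ and $N$, and each adds a point. By Lemma~\ref{lem:serve}, $x<y$ is decided at any stage containing both points. The same is true of $x\prec y$: if the copy $z$ in the definition was created after that stage, the last part of the lemma lets us replace it with its original. So both relations are primitive recursive.

When $T=T_0$, only the first kind of request occurs. Serving it inserts a copy of the interval $[a,b)$ immediately below $a$. So $<$ is linear, each copy is below its original, and $\prec$ coincides with $<$. For example, $P_{T_0,1}$ has order type $\omega+2$.

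\begin{definition}
$O_{T_0,N}$ is the linear order $(P_{T_0,N},<)$. For the other theories, $O_{T,N}$ is the Kleene--Brouwer order on nonempty finite $\prec$-descending sequences in $P_{T,N}$. In every case $O_T$ is the ordered sum $O_{T,1}+O_{T,2}+\cdots$.
\end{definition}

\begin{lemma}\label{lem:free}
If $O_{T,N}$ is well-ordered, then $P_{T,N}$ is a frame containing $S_{T,N}$, with a rank function taking values in $O_{T,N}$.
\end{lemma}
\begin{proof}
We need a rank function with $\rho(y')\le\rho(y)$ whenever $y'$ is a copy of $y$. For $T_0$, use the identity. Otherwise, let $\sigma(y)$ be the least sequence in $O_{T,N}$ ending in $y$. If $x\prec y$ then $\sigma(x)\le\sigma(y)^\frown x<\sigma(y)$. Let $\rho(y)$ be the least element strictly above all $\sigma(x)$ with $x\prec y$, so $\rho(y)\le\sigma(y)$. If $x<y$ then $\rho(x)\le\sigma(x)<\rho(y)$. If $y'$ is a copy of $y$, then $x\prec y'$ implies $x\prec y$, so $\rho(y')\le\rho(y)$.

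Consider an instance of (R) or (C). It involves finitely many points, and finitely many relations among them, since $<_k$ is empty for $k>N$. All of these are present at some stage, and the request is served after that stage. The function $h$ used then restricts to the required map.
\end{proof}

\subsection{Well-Foundedness}

We now realize the seeds in the ordinals. For (R), the argument is the one familiar from \cite{C1,H}. For (C), we need the additional observation that a finite configuration can be moved into an elementary submodel without raising any of its points.

\begin{lemma}\label{lem:real}
For each $N$, $T$ proves that there is a frame containing $S_{T,N}$ whose points are ordinals, with the usual order and with $\rho$ the identity.
\end{lemma}
\begin{proof}
Work in $L$. If $T=T_n$, then $\omega_1,\ldots,\omega_n$ exist in $L$, since they exist in $V$.

We define relations on the ordinals by taking the copying rules as definitions. Let $<_k$ be empty for $k>N$, and proceed by recursion on the last argument $b$. First, for $k=0,\ldots,N-1$ in turn, let $a<_{k+1}b$ hold when $a<b$ and the conclusion of (R) holds for every finite $F\subseteq b$. Then let $(\bar d,\bar c)\lhd(d,b)$ hold when $\bar d<\bar c<d<b$ and the conclusion of (C), with $c=b$, holds for every finite $F\subseteq b$ containing $d$. Each clause refers only to relations already defined. The relations $<_k$ are nested, because a $(k+1)$-map is a $k$-map. So every initial segment of the ordinals is a frame, and it remains to find the seed.

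\emph{The relations $<_N$.} The recursion is $\Delta_1$, and is absolute for admissible $L_b$ with $b>\omega$. For each $k\le N$ there is a formula $\eta_k$ such that, for all such $b$ and all $x<b$,
\[x<_k b\iff L_b\models\eta_k(x).\]
Indeed, $\eta_0$ is trivial, and we obtain $\eta_{k+1}$ by writing out the definition of $x<_{k+1}b$ with $\eta_i(y)$ in place of $y<_i b$.

Fix $m$ sufficiently large in terms of $N$, and let $D=\{\gamma\mid L_\gamma\prec_{\Sigma_m}L\}$. We claim that $a<_N b$ whenever $a<b$ both lie in $D$. Given a finite $F\subseteq b$, list the relations holding among its points, and list the formulas $\eta_i$ with $i<N$ that each point satisfies in $L_b$. Consider the assertion that some tuple of ordinals satisfies these lists and agrees with $F$ at the positions of $F\cap a$. It is expressed by a single formula depending only on $N$, with parameters in $L_a$. It holds in $L_b$, and so, by the choice of $m$, in $L_a$. A tuple witnessing it in $L_a$ gives the required $(N-1)$-map. No point is raised, since each point is either fixed or moved from $[a,b)$ to below $a$.

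\emph{The relation $\lhd$.} Suppose $\lambda<d<c<b$, where $d$ is an uncountable regular cardinal and $b\in D$. We claim that $(\bar d,\bar c)\lhd(d,c)$ for some $\bar d>\lambda$ and some $\bar c$. Taking the union of an $\omega$-chain, choose an elementary submodel $K$ of $L_b$ with $\lambda,d,c\in K$, $|K|<d$, and $K\cap d\in d$. Let $\pi:K\to L_{\bar b}$ be its collapse, and set $\bar d=\pi(d)=K\cap d$ and $\bar c=\pi(c)$. Then $\lambda<\bar d<\bar c<d$. By absoluteness, $\pi$ preserves all our relations.

Let $F\subseteq c$ be finite with $d\in F$. For $y\in F\setminus K$, let $y^*$ be the least ordinal of $K$ above $y$. This exists because $c\in K$. Consider the assertion that there are ordinals $g(y)<c$, for $y\in F$, such that:
\begin{itemize}
\item $g$ preserves the relations among points of $F$ and the relations $y<_i c$,
\item $g(y)=y$ for $y\in F\cap K$,
\item $g(y)<y^*$ for $y\in F\setminus K$.
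\end{itemize}
Written with one existential quantifier for each point of $F$, this has all its parameters in $K$. The identity shows that it holds in $L_b$, so there is such a $g$ with values in $K$. Since $K$ has no ordinals in $[y,y^*)$, we have $g(y)<y$ for $y\in F\setminus K$. The collapse $\pi$ raises no ordinal and fixes those below $\bar d$. So $\pi\circ g$ is the map required by (C).

\emph{The seeds.} For $T_0$, take two points of $D$. For $T_n$ with $n\ge1$, take $c_*<b_*<b_*^+$ in $D$ above $\omega_n$, let $d_i=\omega_i$, and apply the last claim with $\lambda=\omega_{i-1}$. For $\ZFC$, take $a_*\in D$, let $d_1$ be the least cardinal above $a_*$, take $c_*<b_*<b_*^+$ in $D$ above $d_1$, and apply the last claim with $\lambda=a_*$.
\end{proof}

\begin{theorem}\label{thm:wf}
For each $N$, $T$ proves $\WO(O_{T,N})$, the statement that $O_{T,N}$ is well-ordered. The proofs are primitive recursive in $N$.
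\end{theorem}
\begin{proof}
Take the frame of Lemma~\ref{lem:real}. We define a function $f$ from $P_{T,N}$ to this frame which preserves all relations and satisfies $f(y')\le f(y)$ whenever $y'$ is a copy of $y$. The lemma gives $f$ on the seed.

Suppose a request is served using $F$ and $h$. Its image under $f$ holds in the frame. So (R) or (C) gives a map $g$ on $f[F]$, and we choose the lexicographically least one. For each new point, set $f(h(y))=g(f(y))\le f(y)$. The equation $f(h(y))=g(f(y))$ also holds when $h(y)$ is old, by the conditions that (R) and (C) place on $g$. Therefore $f$ preserves every relation we added.

Now $x\prec y$ implies $f(x)<f(y)$. So $\prec$ is well-founded, and $O_{T,N}$ is well-ordered. Apart from the numeral $N$, this proof depends on $N$ only through the formulas $\eta_k$ and the instance of reflection used for $D$, and these are generated primitive recursively.
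\end{proof}

\subsection{The Ordinal Analysis}

\begin{theorem}\label{thm:main}
Let $T$ be $\ZFC$ or one of the theories $T_n$.
\begin{enumerate}
\item $T$ has the same $\Pi^1_1$ theorems as $\ATR+\{\WO(O_{T,N})\mid N\ge1\}$.
\item $\ATR$ proves that $O_T$ is well-ordered if and only if every $\Pi^1_1$ theorem of $T$ is true. In particular, $\ATR+\WO(O_T)$ proves that $T$ is consistent.
\item If $T$ is $\Pi^1_1$-sound, then the order type of $O_T$ is $|T|$. In particular, the order type of $O_{T_0}$ is $|Z_2|$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first check that Corollary~\ref{cor:truth}, for the frames $P_{T,N}$, is provable in $\ATR$ (for which see \cite{S}). Theorem~\ref{thm:interp} is a primitive recursive transformation of proofs. Given $\WO(O_{T,N})$, the rank function of Lemma~\ref{lem:free} is arithmetically definable. Names, sentences, and maps are coded by numbers, and each clause of the forcing relation is arithmetic in $X$ and the earlier values. So the forcing relation exists by arithmetic transfinite recursion along the lexicographic order on $O_{T,N}\times\mathbb N$. Every induction in Section~4 is then on a statement arithmetic in that relation.

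Thus $\ATR$ proves that each $\Pi^1_1$ theorem of $T$ is true provided that $\WO(O_{T,N})$ holds for the $N$ computed from its proof. This gives one direction of (1) and of (2). The other directions follow from Theorem~\ref{thm:wf}, since $T$ includes $\ATR$ and each $\WO(O_{T,N})$ is $\Pi^1_1$.

For (3), $T$ proves that each finite sum $O_{T,1}+\cdots+O_{T,N}$ is well-ordered, so the order type of $O_T$ is at most $|T|$. Conversely, by Theorem~\ref{thm:bound} and Lemma~\ref{lem:free}, the order type of each provable primitive recursive well-order is at most that of some $O_{T,N}$.
\end{proof}

For second order arithmetic, this gives a description of the ordinal which does not depend on any choice of notations.

\begin{cor}
$|Z_2|$ is the least ordinal carrying nonempty relations ${<_1}\supseteq{<_2}\supseteq\cdots$, contained in its usual order, which satisfy \textup{(R)}. Here $\rho$ is the identity and $\lhd$ is empty.
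\end{cor}
\begin{proof}
Any such ordinal is a frame containing every $S_{T_0,N}$, so it is at least $|Z_2|$ by Theorem~\ref{thm:bound}. The order $O_{T_0}$ carries such relations: use those of its summands, and extend each map given by (R) by the identity on earlier summands.
\end{proof}

Finally, we return to cut-free deductions.

\begin{cor}\label{cor:cutfree}
Suppose $O_T$ is well-ordered, $\theta$ is arithmetic, and $T$ proves the sentence $\forall X\,\theta(X)$. Then, for some $N$, $\theta(X)$ has a cut-free deduction in $\omega$-logic whose height is at most the order type of $O_{T,N}$. If $\theta$ is an existential sentence, the deduction is finite.
\end{cor}
\begin{proof}
Consider Sch\"utte's proof search tree for $\theta(X)$; see \cite{P}. It is primitive recursive, and provably in $T$ it is well-founded exactly when $\forall X\,\theta(X)$ holds, in which case it is a cut-free deduction. So $T$ proves that it is well-founded, and Theorem~\ref{thm:bound} and Lemma~\ref{lem:free} bound its height. A cut-free deduction of an existential sentence does not use the $\omega$ rule, so it is finite by K\"onig's lemma.
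\end{proof}

The last assertion, for $T=T_0$, recovers the concluding theorem of \cite{T1} for $\Sigma_1$ sentences.

\begin{thebibliography}{99}

\bibitem{A1} T. Arai, \emph{Lifting proof theory to the countable ordinals: Zermelo--Fraenkel set theory}, J. Symb. Log. 79 (2014), 325--354.

\bibitem{A2} T. Arai, \emph{An ordinal analysis of $\Pi_N$-Collection}, arXiv:2311.12459.

\bibitem{C1} T. J. Carlson, \emph{Elementary patterns of resemblance}, Ann. Pure Appl. Logic 108 (2001), 19--77.

\bibitem{C2} T. J. Carlson, \emph{Patterns of resemblance of order 2}, Ann. Pure Appl. Logic 158 (2009), 90--124.

\bibitem{Fre} A. Freund, \emph{Patterns of resemblance and Bachmann--Howard fixed points}, arXiv:2012.10292.

\bibitem{Fri} H. Friedman, \emph{The consistency of classical set theory relative to a set theory with intuitionistic logic}, J. Symb. Log. 38 (1973), 315--319.

\bibitem{H} R. Hunter, \emph{Well-orderedness of the Bashicu matrix system}, arXiv:2307.04606.

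\bibitem{Mc} C. McLarty, \emph{Interpreting set theory in higher order arithmetic}, arXiv:1207.6357.

\bibitem{MS} A. Montalb\'an and R. A. Shore, \emph{The limits of determinacy in second-order arithmetic}, Proc. Lond. Math. Soc. 104 (2012), 223--252.

\bibitem{P} W. Pohlers, \emph{Proof Theory: The First Step into Impredicativity}, Springer, 2009.

\bibitem{S} S. G. Simpson, \emph{Subsystems of Second Order Arithmetic}, 2nd ed., Cambridge University Press, 2009.

\bibitem{Ta} D. Taranovsky, \emph{Ordinal notation}, arXiv:1610.04633.

\bibitem{T1} H. Towsner, \emph{Proofs that modify proofs}, arXiv:2403.17922.

\bibitem{T2} H. Towsner, \emph{Polymorphic ordinal notations}, arXiv:2504.02131.

\bibitem{T3} H. Towsner, \emph{Proofs that modify proofs, 1/2}, arXiv:2506.16491.

\bibitem{W} G. Wilken, \emph{Pure patterns of order 2}, arXiv:1608.08421.

\end{thebibliography}

\end{document}
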